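\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dimh}{\dim_H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}

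\title{Hausdorff measure of the Rauzy gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Rauzy gasket has zero Hausdorff measure in its dimension $s$, and that it misses having positive measure only by a logarithmic factor. For the gauge $r^s(\log 1/r)^a$, the measure of the gasket is zero if $a\le(2-s)/(2s-3)$, and it is not $\sigma$-finite if $a$ is large. The first statement comes from a quantitative form of the sub-invariance of Hausdorff content. The second comes from the absolute continuity of the projections of the K\"aenm\"aki measure in typical Furstenberg directions. Along the way we obtain a new proof of the formula for $s$, which uses no additive combinatorics.
\end{abstract}

\section{Introduction}

Let $\Delta=\{x\in[0,\infty)^3:x_1+x_2+x_3=1\}$, and let
$$
A_1=\begin{pmatrix}1&1&1\\0&1&0\\0&0&1\end{pmatrix},\qquad
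A_2=\begin{pmatrix}1&0&0\\1&1&1\\0&0&1\end{pmatrix},\qquad
A_3=\begin{pmatrix}1&0&0\\0&1&0\\1&1&1\end{pmatrix}.
$$
An invertible non-negative matrix $A$ acts on $\Delta$ by $f_A(x)=Ax/|Ax|_1$. The \textit{Rauzy gasket} is the compact set
$$
\cR=\bigcap_{n\ge1}\ \bigcup_{i_1,\ldots,i_n\in\{1,2,3\}}f_{A_{i_1}\cdots A_{i_n}}(\Delta).
$$
For a gauge function $h$, the Hausdorff content of a set $E$ is
$$
\cH^h_\infty(E)=\inf\Big\{\sum_ih(\diam U_i):E\subseteq\bigcup_iU_i\Big\}.
$$
The Hausdorff measure $\cH^h(E)$ is the limit of the same infimum as the diameters of the covering sets are required to tend to zero. The two quantities vanish on the same sets. For $h(r)=r^s$ we write $\cH^s$.

The set $\cR$ was found independently in several subjects. It appears in the work of Arnoux and Rauzy \cite{AR} on words of low complexity, in that of Levitt \cite{Levitt} on pseudogroups of rotations, and in that of De Leo and Dynnikov \cite{DD} on Novikov's problem about plane sections of periodic surfaces. It has zero area; see Arnoux and Starosta \cite{AS}. Avila, Hubert and Skripchenko \cite{AHS} proved that $\dimh\cR<2$. Explicit bounds were given by Guti\'errez-Romo and Matheus \cite{GM} from below, and by Pollicott and Sewell \cite{PS} from above; the latter show that $\dimh\cR<7/4$. Finally, Jurga \cite{Jurga} and Jiao, Li, Pan and Xu \cite{JLPX} proved that $\dimh\cR$ equals the affinity dimension of the system. See also De Leo \cite{DeLeo} for recent related work.

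Once the dimension is known, the next problem is the measure in that dimension. For the Apollonian gasket, the conformal relative of $\cR$, this measure is positive and finite by Sullivan \cite{Sullivan} and Mauldin and Urba\'nski \cite{MU}. For self-affine carpets it can be infinite, by Peres \cite{Peres}. To our knowledge, it has not been decided whether the measure of $\cR$ in its dimension is zero or positive, and no lower bound finer than the dimension has been available. The proofs in \cite{Jurga,JLPX} approximate $\cR$ from inside by subsystems and rely on the entropy methods behind \cite{BHR}, so they lose an arbitrarily small power of the scale.

For dominated planar self-affine sets, the Hausdorff measure at the affinity dimension $s$ was studied by B\'ar\'any, K\"aenm\"aki and Yu \cite{BKY} when $s\le1$ and by B\'ar\'any \cite{Barany} when $s>1$. The key observation of \cite{Barany} is that subadditivity makes the Hausdorff content of slices a sub-eigenfunction of a Perron--Frobenius operator with leading eigenvalue one, so that it must be an eigenfunction. As a result, the measure is positive only if the K\"aenm\"aki measure is a mass distribution, and then no slice in a Furstenberg direction has dimension above $s-1$. Conversely, under a separation condition, bounded densities of the projections in these directions imply positive measure.

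These theorems do not cover $\cR$. Its maps are projective and have neutral fixed points, and the system is not dominated, since $A_1A_2A_3$ has non-real eigenvalues. In this paper we turn both halves of B\'ar\'any's argument into quantitative estimates which need no domination, and use them to settle the problem for $\cR$.

\subsection{Main results}

We first remove the neutral fixed points by inducing. Let $T=f_{A_1}(\Delta)=\{x\in\Delta:x_1\ge1/2\}$. For $j=1,2$, let $\Pi_j$ be the matrix which exchanges the coordinates $1$ and $j+1$. Put
$$
I=\{1,2,\ldots\}\times\{1,2\},\qquad B_{(k,j)}=A_1^k\Pi_j.
$$
Let $\Sigma=I^\bbN$, let $\Sigma_*$ be the set of finite words, and let $[w]\subseteq\Sigma$ be the cylinder of $w\in\Sigma_*$. For $w=i_1\ldots i_n$ write $|w|=n$, $B_w=B_{i_1}\cdots B_{i_n}$ and $g_w=f_{B_w}|_T$. If $\sigma_1\ge\sigma_2\ge\sigma_3$ are the singular values of $B_w$, then $\sigma_1\sigma_2\sigma_3=1$, and we set
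$$
\alpha_1(w)=\frac{\sigma_2}{\sigma_1}=\frac{\|B_w^{-1}\|}{\|B_w\|^2},\qquad
\alpha_2(w)=\frac{\sigma_3}{\sigma_1}=\frac1{\|B_w\|\|B_w^{-1}\|}.
$$
For $t\in(1,2]$, the singular value function and the pressure are
$$
\varphi^t(w)=\alpha_1(w)\alpha_2(w)^{t-1}=\|B_w\|^{-t-1}\|B_w^{-1}\|^{2-t},\qquad
P(t)=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\varphi^t(w).
$$
We will see that $P$ has a unique zero $s$, the \textit{affinity dimension}, and that $3/2<s<2$. For $a\ge0$, let
$$
h_a(r)=r^s\big(\log(e+1/r)\big)^a.
$$

\begin{theorem}\label{thm:zero}
If $0\le a\le\dfrac{2-s}{2s-3}$, then $\cH^{h_a}(\cR)=0$. In particular, $\cH^s(\cR)=0$.
\end{theorem}

The next theorem shows that a power of the logarithm is the right size for the correction.

\begin{theorem}\label{thm:infinite}
There exists $A<\infty$ such that, for every $a>A$, the measure $\cH^{h_a}$ is not $\sigma$-finite on $\cR$.
\end{theorem}

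Together, the two theorems give $\dimh\cR=s$. This is the result of \cite{Jurga,JLPX}, which we do not use. Since $s<7/4$ by \cite{PS}, we also get the following.

\begin{corollary}
The Rauzy gasket has zero Hausdorff measure in its Hausdorff dimension. Moreover, there is a number $a_*$ with
$$
\frac12<\frac{2-s}{2s-3}\le a_*<\infty
$$
such that $\cH^{h_a}(\cR)=0$ for $a<a_*$ and $\cH^{h_a}(\cR)=\infty$ for $a>a_*$.
\end{corollary}

In Section~\ref{sec:prelim} we construct the K\"aenm\"aki measure $\mu$ on $\cR\cap T$ and the Furstenberg measure $\nu$ on the projective plane. The Furstenberg directions are given by the pencils of lines through the points of $\spt\nu$. We deduce Theorem~\ref{thm:infinite} from the following result.

\begin{theorem}\label{thm:proj}
There exist $C,\eta>0$ such that
\begin{enumerate}[(i)]
\item for $\nu$-almost every $z$, the radial projection of $\mu$ from $z$ is absolutely continuous with density in $L^{1+\eta}$;
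\item $\mu\{x:\mu(B(x,r))>Kr^s\}\le CK^{-\eta}$ for all $r>0$ and $K\ge1$.
\end{enumerate}
\end{theorem}

Estimates of this type are known when the dimensions of a self-affine measure and of its Furstenberg measure add up to more than $2$. See Rapaport \cite{Rapaport} for the dimension, and Algom, Rodriguez Hertz and Wang \cite{ARW} for absolute continuity. No such bound for $\nu$ is given in advance here. We obtain it by playing the projection estimates of Kaufman \cite{Kaufman} and Falconer \cite{Falconer} against each other, in the spirit of the bootstrapping of radial projections in \cite{OSW}. The argument closes because $s>3/2$ and because of two special features of the matrices: the bound on $\sigma_2$ due to Avila and Delecroix \cite{AD}, and the conjugacy between $A_i$ and its transpose, which links the system to the fully subtractive algorithm \cite{AS}.

\subsection{The edges of the gasket}

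The exponent in Theorem~\ref{thm:zero} comes from the edges of $\Delta$. They are contained in $\cR$, so they are slices of dimension $1>s-1$. The $1/L$-neighbourhood of an edge has $\mu$-measure at least of order $L^{3-2s}$, while its $s$-dimensional content is at most of order $L^{1-s}$. Thus, at any scale, a part of relative measure $L^{3-2s}$ can be covered at a cost which is smaller than its measure by the factor $L^{2-s}$. Over $n$ scales, one expects to gain the factor $n^{(2-s)/(2s-3)}$. Section~\ref{sec:zero} makes this precise.

We do not determine $a_*$, and our upper bound for it is not explicit. Are the edges the worst obstruction, so that $a_*=(2-s)/(2s-3)$?

\section{Preliminaries}\label{sec:prelim}

We write $X\lesssim Y$ if $X\le CY$ for a constant $C$ depending only on exponents which have been fixed, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The transpose of $B$ is $B^*$, and $\one=(1,1,1)$. Points of $\RP^2$ are represented by unit vectors. We also regard $T$ as a subset of $\RP^2$; on $T$, the angular and Euclidean metrics are comparable.

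\subsection{Geometry of the cylinders}

Let $Q$ be the $3\times3$ matrix with zeros on the diagonal and ones elsewhere. The matrix $QA_1$ is symmetric and $Q$ commutes with $\Pi_j$, so
\begin{equation}\label{eq:transpose}
B_{(k,j)}^*Q=Q\Pi_jA_1^k.
\end{equation}
Put $T^\vee=Q\Pi_1T\cup Q\Pi_2T$. These two triangles meet in one point. Since $A_1$ maps $[0,\infty)^3$ into the cone over $T$, \eqref{eq:transpose} shows that $B_w^*$ maps $Q\Delta$ into the cone over $T^\vee$ for every non-empty $w$. Each $m\in T^\vee$ has $m_1\ge1/2$ and coordinates in $[0,1]$, so
\begin{equation}\label{eq:pairing}
\langle m,x\rangle\asymp1\qquad\text{for }m\in T^\vee,\ x\in T.
\end{equation}

\begin{lemma}\label{lem:geom}
For all $w\in\Sigma_*$, $x,x'\in T$ and $m\in T^\vee$,
\begin{enumerate}[(i)]
\item $|B_wx|\asymp|B_w^*m|\asymp\|B_w\|\gtrsim(3/2)^{|w|}$;
\item $\sigma_2(B_w)\lesssim1$;
\item $|g_w(x)-g_w(x')|\asymp\|B_w\|^{-2}\,|(B_w^{-1})^*(x\times x')|$;
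\item $g_w=\Lambda_w\circ\psi_w$, where $\psi_w$ is a projective map of $T$ onto itself with uniformly bounded bi-Lipschitz constant, and $\Lambda_w$ is an affine map whose singular values are comparable to $\alpha_1(w)$ and $\alpha_2(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $w$ be non-empty. As $Q\one=2\cdot\one$, the vector $B_w^*\one$ lies in the cone over $T^\vee$. By \eqref{eq:pairing},
$$
|B_wx|_1=\langle B_w^*\one,x\rangle\asymp|B_w^*\one|\asymp\|B_w\|.
$$
Since $g_w(T)\subseteq T$, we also have $|B_w^*m|\gtrsim\langle m,B_wx\rangle\asymp|B_wx|_1$. The lower bound follows from $|B_ix|_1\ge3/2$ for $i\in I$ and $x\in T$.

(ii) We recall the argument of \cite{AD}. Call $y\in\bbR^3$ \textit{mixed} if $\min y_i\le0\le\max y_i$. For mixed vectors, $\osc(y)=\max y_i-\min y_i$ is comparable to $|y|$. If $A_1^*y=y_1\one+(0,y_2,y_3)$ is mixed, then so is $y$, and hence
$$
\osc(A_1^*y)=\osc(0,y_2,y_3)\le\osc(y).
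$$
By induction, $|B_w^*y|\lesssim|y|$ whenever $B_w^*y$ is mixed. This applies to every $y$ in the plane orthogonal to $B_w\one$, and (ii) follows from the min-max principle.

(iii) For $p,p'\in\Delta$ we have $|p-p'|\asymp|p\times p'|$. Now use (i) and the identity $B_wx\times B_wx'=\pm(B_w^{-1})^*(x\times x')$.

(iv) Let $p_1,p_2,p_3$ be the vertices of $T$, and let $\Lambda_w$ be the affine map with $\Lambda_w(p_i)=g_w(p_i)$. Then $\psi_w=\Lambda_w^{-1}\circ g_w$ multiplies the barycentric coordinates by the weights $|B_wp_i|_1$ and normalises. These weights are comparable by (i), so $\psi_w$ is uniformly bi-Lipschitz. The vectors $p_i\times p_j$, $i<j$, form a basis, so $\diam g_w(T)\asymp\alpha_1(w)$ by (iii). The area of $g_w(T)$ is comparable to $|\det(g_w(p_1),g_w(p_2),g_w(p_3))|\asymp\|B_w\|^{-3}=\alpha_1(w)\alpha_2(w)$.
\end{proof}

By parts (i) and (ii),
\begin{equation}\label{eq:pisot}
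\|B_{uv}\|\asymp\|B_u\|\|B_v\|,\qquad\alpha_1(w)\lesssim(2/3)^{|w|},\qquad\alpha_1(w)^2\lesssim\alpha_2(w).
\end{equation}
By (iv), the singular values of the derivative of $g_w$ are everywhere comparable to $\alpha_1(w)$ and $\alpha_2(w)$. The chain rule gives
\begin{equation}\label{eq:chain}
\alpha_2(u)\alpha_2(v)\lesssim\alpha_2(uv)\lesssim\min\{\alpha_2(u)\alpha_1(v),\ \alpha_1(u)\alpha_2(v)\}.
\end{equation}
We will often use the following consequence. For $r>0$ and $K\ge2$,
\begin{equation}\label{eq:overlap}
\text{every word has $O(\log K)$ prefixes, and $O(\log K)$ suffixes, with $r\le\alpha_2\le Kr$.}
\end{equation}

The triangles $g_i(T)$, $i\in I$, have disjoint interiors. Define $\pi\colon\Sigma\to T$ by $\{\pi(\omega)\}=\bigcap_ng_{\omega_1\ldots\omega_n}(T)$, and let $X=\pi(\Sigma)$. We have
$$
\cR\cap T=\{(1,0,0)\}\cup\bigcup_{i\in I}g_i(\cR\cap T).
$$
Hence $X\subseteq\cR\cap T$, and the difference is countable. As $\cR$ is a union of three isometric copies of $\cR\cap T$, it suffices to prove Theorems~\ref{thm:zero} and~\ref{thm:infinite} for $X$.

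The next lemma describes the cylinders along the edge $\{x_3=0\}$.

\begin{lemma}\label{lem:edge}
For every $L\ge1$ there is a set $\cE(L)$ of words in the letters $(k,1)$, $k\ge1$, such that $\#\cE(L)\asymp L^2$ and every $v\in\cE(L)$ satisfies
$$
\alpha_1(v)\asymp L^{-1},\qquad\alpha_2(v)\asymp L^{-2},\qquad g_v(T)\subseteq\{x\in T:x_3\lesssim L^{-1}\}.
$$
\end{lemma}

\begin{proof}
The matrix $B_{(k,1)}$ preserves the third coordinate and acts on the plane $\{x_3=0\}$ by $\left(\begin{smallmatrix}k&1\\1&0\end{smallmatrix}\right)$. So for $v=(k_1,1)\ldots(k_n,1)$ the first column of $B_v$ is $(q,p,0)$, where $q/p$ is the continued fraction $[k_1;k_2,\ldots,k_n]$ in lowest terms. Let $\cE(L)$ consist of those $v$ for which $L\le q\le2L$. Every rational $q/p\ge1$ comes from one or two words, so $\#\cE(L)\asymp L^2$.

By Lemma~\ref{lem:geom}(i), $|B_vx|_1\asymp\|B_v\|\asymp L$ on $T$, which gives the inclusion. The restriction of $B_v$ to $\{x_3=0\}$ has determinant $\pm1$ and norm comparable to $L$, so $\|B_v^{-1}\|\gtrsim L$. On the other hand, $\|B_v^{-1}\|=\sigma_1\sigma_2\lesssim L$.
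\end{proof}

\subsection{The K\"aenm\"aki measure}

The matrices $B_i$ have no common invariant line or plane. Indeed, their linear span contains $\Pi_1$, $\Pi_2$ and $A_1\Pi_1$. The only proper non-zero subspaces preserved by $\Pi_1$ and $\Pi_2$ are $\bbR\one$ and $\one^\perp$, and $A_1$ preserves neither. By compactness, as in Feng \cite{Feng}, there is a finite set $\cC\subset\Sigma_*$ such that $\max_{c\in\cC}\|MB_c^{-1}M'\|\gtrsim\|M\|\|M'\|$ for all matrices $M,M'$. Together with \eqref{eq:pisot}, this gives
\begin{equation}\label{eq:quasi}
\varphi^t(uv)\lesssim\varphi^t(u)\varphi^t(v)\lesssim\max_{c\in\cC}\varphi^t(ucv)\qquad\text{for }u,v\in\Sigma_*,\ t\in(1,2].
\end{equation}
We use the following theorem of K\"aenm\"aki and Reeve \cite[Section~3]{KR}. If a positive function $\varphi$ on the finite words over a countable alphabet satisfies \eqref{eq:quasi} with a finite set $\cC$, and has finite pressure $P$, then there is an ergodic shift-invariant probability measure which gives each cylinder $[w]$ a mass comparable to $e^{-|w|P}\varphi(w)$.

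\begin{proposition}\label{prop:gibbs}
The pressure has a unique zero $s$, and $3/2<s<2$. There is an ergodic probability measure $\mu_K$ on $\Sigma$ with $\mu_K([w])\asymp\varphi^s(w)$ for all $w\in\Sigma_*$.
\end{proposition}

\begin{proof}
For a single letter $i=(k,j)$ we have $\alpha_1(i)\asymp k^{-1}$ and $\alpha_2(i)\asymp k^{-2}$. So $P$ is finite on $(1,2]$. It is convex, and it is strictly decreasing by \eqref{eq:pisot}.

The triangles $g_i(T)$ omit an open subset of $T$. By Lemma~\ref{lem:geom}(iv), the total area of the triangles $g_w(T)$ with $|w|=n$ therefore decays exponentially, and $P(2)<0$. By Lemma~\ref{lem:edge}, $\sum_{v\in\cE(L)}\varphi^{3/2}(v)\asymp1$ for all $L$. So $\sum_w\varphi^{3/2}(w)=\infty$ and $P(3/2)\ge0$. Hence there is a unique zero $s\in[3/2,2)$, and the quoted theorem gives $\mu_K$.

Suppose that $s=3/2$. By \eqref{eq:overlap}, the union of the cylinders $[v]$, $v\in\cE(2^n)$, has measure bounded below independently of $n$. The upper limit of these sets has positive measure and consists of sequences without the letter $(1,2)$. This contradicts ergodicity.
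\end{proof}

From now on we write $\varphi=\varphi^s$ and $\mu=\pi_*\mu_K$. Since $\mu_K([wv])\lesssim\mu_K([w])\mu_K([v])$, we have
\begin{equation}\label{eq:cond}
\mu_K\big([w]\cap\pi^{-1}(g_w(E))\big)\lesssim\varphi(w)\mu(E)\qquad\text{for Borel }E\subseteq T.
\end{equation}
For $0<r<1$, let $\cW(r)$ be the set of words $w$ such that $\alpha_2(w)\le r$ and $\alpha_2(w')>r$ for every proper prefix $w'$ of $w$. The cylinders of these words partition $\Sigma$. Define $\cV(r)$ in the same way, with suffixes in place of prefixes. As the alphabet is infinite, $\alpha_2(w)$ can be much smaller than $r$ for such words, but this is rare.

\begin{lemma}\label{lem:overshoot}
For all $0<r<1$,
$$
\sum_{w\in\cW(r)\cup\cV(r)}\varphi(w)\Big(\frac r{\alpha_2(w)}\Big)^{1/4}\lesssim1.
$$
\end{lemma}

\begin{proof}
Write $w\in\cW(r)$ as $w=ui$ with $i=(k,j)$, and let $n\ge0$ satisfy $2^nr<\alpha_2(u)\le2^{n+1}r$. By \eqref{eq:chain}, $1\le r/\alpha_2(w)\lesssim2^{-n}k^2$. For fixed $n$, the sum of $\varphi(u)$ is bounded, by \eqref{eq:overlap} and Proposition~\ref{prop:gibbs}. So the sum over $\cW(r)$ is at most a constant times
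$$
\sum_{n\ge0}\ \sum_{k\gtrsim2^{n/2}}k^{1-2s}(2^{-n}k^2)^{1/4}\lesssim\sum_{n\ge0}2^{-n(s-1)}.
$$
For $\cV(r)$, write $w=iu$ and argue in the same way.
\end{proof}

\begin{lemma}\label{lem:tube}
There is $\eta>0$ such that the $\delta$-neighbourhood of any line has $\mu$-measure $\lesssim\delta^\eta$. In particular, $\mu$ has no atoms.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ with $(2+\varepsilon)(2-s)<1$. By \eqref{eq:pisot}, the triangles $g_w(T)$ with $w\in\cW(\delta^2)$ have diameter $\lesssim\delta$. So those which meet the neighbourhood have total area $\lesssim\delta$. Since $\varphi(w)$ is comparable to the area times $\alpha_2(w)^{s-2}$, the words with $\alpha_2(w)\ge\delta^{2+\varepsilon}$ contribute $\lesssim\delta^{1-(2+\varepsilon)(2-s)}$. The others contribute $\lesssim\delta^{\varepsilon/4}$, by Lemma~\ref{lem:overshoot}.
\end{proof}

\subsection{Perron--Frobenius operator and its eigenmeasure}

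Without domination, the Furstenberg directions have to be carried along as part of the state. We do this as in Guivarc'h and Le Page \cite{GL}. Let
$$
\cF=\{(m,z)\in T^\vee\times\RP^2:\langle m,z\rangle=0\}.
$$
For $w\in\Sigma_*$, define $G_w\colon\cF\to\cF$ by $G_w(m,z)=(B_w^*m,B_w^{-1}z)$, where both coordinates are normalised. Let
$$
J_w(m,z)=\Big(\frac{|B_w^*m|_1}{|m|_1}\Big)^{-s-1}|B_w^{-1}z|^{2-s}.
$$
Then $G_{uv}=G_v\circ G_u$ and $J_{uv}=J_u\cdot(J_v\circ G_u)$. By Lemma~\ref{lem:geom}(i),
\begin{equation}\label{eq:J}
J_w(m,z)\asymp\varphi(w)\big(|B_w^{-1}z|/\|B_w^{-1}\|\big)^{2-s}\le\varphi(w).
\end{equation}
Hence $\cL F=\sum_{i\in I}J_i\cdot F\circ G_i$ is a bounded positive operator on $C(\cF)$. By the Schauder--Tychonoff theorem, there are a probability measure $\widetilde\nu$ on $\cF$ and $\lambda>0$ with $\cL^*\widetilde\nu=\lambda\widetilde\nu$. Let $\mu^\vee$ and $\nu$ be its marginals on $T^\vee$ and $\RP^2$. We call $\nu$ the \textit{Furstenberg measure}. Put $\nu_w=(G_w)_*(J_w\widetilde\nu)$.

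\begin{proposition}\label{prop:nu}
The following hold.
\begin{enumerate}[(i)]
\item The support of $\nu$ is invariant under every $B_w^{-1}$ and has positive distance from $T$.
\item There is $c_0>0$ such that $\nu\{z:|Mz|\ge c_0\|M\|\}\ge c_0$ for every matrix $M$. The total mass of $\nu_w$ is comparable to $\varphi(w)$, and $\lambda=1$.
\item For $0<r<1$ and $K\ge2$,
$$
\widetilde\nu=\sum_{v\in\cV(r)}\nu_v\qquad\text{and}\qquad\sum_{r\le\alpha_2(w)\le Kr}\nu_w\lesssim(\log K)\,\widetilde\nu.
$$
\item $\mu^\vee\lesssim(Q\Pi_1)_*\mu+(Q\Pi_2)_*\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Invariance follows from $\nu_w\le\lambda^{|w|}\widetilde\nu$, and the separation from $T$ follows from \eqref{eq:pairing}. By irreducibility, $\spt\nu$ spans $\bbR^3$. So $\int|Mz|\,d\nu(z)\gtrsim\|M\|$ by compactness, which gives $c_0$. By \eqref{eq:J}, $\nu_w$ has mass comparable to $\varphi(w)$. Thus $\lambda^n\asymp\sum_{|w|=n}\varphi(w)\asymp1$, and $\lambda=1$.

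It follows that $\nu_v=\sum_{i\in I}\nu_{iv}$ for every $v$. The words in either sum in (iii) have bounded length, so we may expand each $\nu_v$ over the words of one large length which have the suffix $v$. Then (iii) follows from the definition of $\cV(r)$ and from \eqref{eq:overlap}.

For (iv), let $v=(k_0,j_0)\ldots(k_n,j_n)$ and $w=(k_n,j_{n-1})\ldots(k_1,j_0)$. By \eqref{eq:transpose},
$$
B_v^*Q=Q\Pi_{j_n}B_wA_1^{k_0}.
$$
So the first marginal of $\nu_v$ is carried by $Q\Pi_{j_n}g_w(T)$. The same identity, applied to $v$ without its first letter, gives $\varphi(v)\lesssim k_0^{1-2s}\varphi(w)$. The word $v$ is determined by $k_0$, $j_n$ and $w$. Summing over $k_0$, we see that $\mu^\vee$ is a sum, over $j\in\{1,2\}$ and $|w|=n$, of measures of mass $\lesssim\mu_K([w])$ carried by $Q\Pi_jg_w(T)$. The diameters of these triangles tend to zero uniformly as $n\to\infty$, and (iv) follows.
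\end{proof}

\section{Vanishing of the measure}\label{sec:zero}

In this section $a=(2-s)/(2s-3)$, $\kappa=1/a$ and $h=h_a$. It is enough to prove Theorem~\ref{thm:zero} for this value of $a$. Consider the normalised content
$$
H(w)=\frac{\cH^h_\infty(\pi[w])}{\mu_K([w])}.
$$
If $r\le d$, then a planar convex set of diameter $\lesssim d$ and area $\lesssim dr$ can be covered by $\lesssim d/r$ balls of radius $r$, because its $r$-neighbourhood has area $\lesssim dr$. Applied to $g_w(T)$, this gives
\begin{equation}\label{eq:Hbound}
H(w)\lesssim\big(\log(e+1/\alpha_2(w))\big)^a.
\end{equation}

By subadditivity, $H(w)$ is at most the average of $H$ over any partition of $[w]$ into cylinders. This is the sub-invariance used in \cite{Barany}, where boundedness forces it to be an equality. Our $H$ is not bounded a priori, so we measure the defect instead.

\begin{lemma}\label{lem:defect}
Let $[w]$ be partitioned into cylinders $[w']$, and let $E$ be a union of some of them, possibly empty. If $\cH^h_\infty(\pi E)\le\frac12H(w)\mu_K(E)$, then
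$$
\sum_{w'}\mu_K([w'])H(w')^2\ge H(w)^2\Big(\mu_K([w])+\frac14\mu_K(E)\Big).
$$
\end{lemma}

\begin{proof}
Define a function $F$ on $[w]$ as follows. On $E$ it is the constant $\cH^h_\infty(\pi E)/\mu_K(E)$, and on each $[w']$ outside $E$ it is $H(w')$. By subadditivity, the value of $F$ on $E$ is at most the average of $H(w')$ over $E$. So the left-hand side is at least $\int F^2d\mu_K$, by the Cauchy--Schwarz inequality. Again by subadditivity, $\int F\,d\mu_K\ge H(w)\mu_K([w])$. Therefore
$$
\int F^2d\mu_K\ge H(w)^2\mu_K([w])+\int(F-H(w))^2d\mu_K.
$$
Finally, $F\le H(w)/2$ on $E$.
\end{proof}

The edges provide such sets $E$ in every cylinder.

\begin{lemma}\label{lem:strip}
For all $w\in\Sigma_*$ and $L\ge1$ there is a set $E\subseteq[w]$ which is a union of cylinders $[w']$ with $\alpha_2(w')\gtrsim\alpha_2(w)L^{-2}$, and which satisfies
$$
\mu_K(E)\gtrsim L^{3-2s}\mu_K([w]),\qquad
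\cH^h_\infty(\pi E)\lesssim L^{s-2}\big(\log(e+L/\alpha_2(w))\big)^a\mu_K(E).
$$
\end{lemma}

\begin{proof}
By \eqref{eq:quasi} and the pigeonhole principle, there are $c\in\cC$ and $\cE'\subseteq\cE(L)$ with $\#\cE'\gtrsim L^2$ such that
$$
\varphi(wcv)\gtrsim\varphi(w)\varphi(v)\asymp\varphi(w)L^{1-2s}\qquad\text{for }v\in\cE'.
$$
Let $E=\bigcup_{v\in\cE'}[wcv]$. These cylinders have bounded overlap by \eqref{eq:overlap}, which gives the lower bound for $\mu_K(E)$. The bound for $\alpha_2(wcv)$ follows from \eqref{eq:chain}.

By Lemma~\ref{lem:edge}, $\pi E$ lies in the image under $g_{wc}$ of a strip $\{x\in T:x_3\le C/L\}$. This image is convex, has diameter $\lesssim\alpha_1(w)$, and has area $\lesssim\alpha_1(w)\alpha_2(w)/L$. Covering it by balls of radius $\alpha_2(w)/L$, we obtain
$$
\cH^h_\infty(\pi E)\lesssim\varphi(w)L^{1-s}\big(\log(e+L/\alpha_2(w))\big)^a.
$$
It remains to use $\varphi(w)\lesssim L^{2s-3}\mu_K(E)$.
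\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Suppose that $S_*=\cH^h_\infty(X)^2>0$. Fix a constant $b>\max\{64a,\ 12/(2s-3)\}$. For large $n$, let
$$
t_n=bn\log n,\qquad r_n=e^{-t_n},\qquad S_n=\sum_{w\in\cW(r_n)}\mu_K([w])H(w)^2.
$$
Then $t_n\le n^2$ and $r_{n+1}\le n^{-b}r_n$. By subadditivity and the Cauchy--Schwarz inequality, $S_n\ge S_*$. By \eqref{eq:Hbound},
$$
H(w)^2\lesssim t_n^{2a}\big(r_n/\alpha_2(w)\big)^{1/8}\qquad\text{for }w\in\cW(r_n).
$$
Lemma~\ref{lem:overshoot} now gives $S_n\lesssim t_n^{2a}$. It also shows that the words with $\alpha_2(w)<n^{-b/2}r_n$ contribute $\lesssim n^{4a-b/16}$ to $S_n$, and this tends to zero.

Call $w\in\cW(r_n)$ \textit{regular} if $\alpha_2(w)\ge n^{-b/2}r_n$ and $H(w)^2\ge S_*/4$. For large $n$, the regular words contribute at least $S_n/2$ to $S_n$. For a regular word, define $L$ by
$$
L^{2-s}=C_1t_n^a/H(w),
$$
where $C_1$ is a large constant. By \eqref{eq:Hbound} we have $H(w)\lesssim t_n^a$, so $L\ge1$. For large $n$ we also have $L\le n^{3/(2s-3)}$.

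Let $E$ be the set given by Lemma~\ref{lem:strip}. Its cylinders satisfy $\alpha_2(w')\gtrsim r_nn^{-b/2-6/(2s-3)}$, and by \eqref{eq:chain} so do all their prefixes. By the choice of $b$, this bound exceeds $r_{n+1}$ for large $n$. So $E$ is a union of cylinders of words in $\cW(r_{n+1})$. Moreover, $\log(e+L/\alpha_2(w))\le2t_n$ for large $n$. If $C_1$ was chosen large enough, then
$$
\cH^h_\infty(\pi E)\le\tfrac12H(w)\mu_K(E).
$$
Since $L^{3-2s}=(C_1t_n^a/H(w))^{-\kappa}$, we also have
$$
\mu_K(E)\gtrsim t_n^{-1}H(w)^\kappa\mu_K([w]).
$$

Apply Lemma~\ref{lem:defect} to the partition of each $[w]$, $w\in\cW(r_n)$, given by $\cW(r_{n+1})$. We use the above $E$ if $w$ is regular, and $E=\emptyset$ otherwise. With Jensen's inequality, this gives
$$
S_{n+1}-S_n\gtrsim\frac1{t_n}\sum_{w\text{ regular}}\mu_K([w])H(w)^{2+\kappa}\ge\frac1{t_n}\Big(\frac{S_n}2\Big)^{1+\kappa/2}.
$$
Since $S_n^{\kappa/2}\lesssim t_n$, it follows that
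$$
S_n^{-\kappa/2}-S_{n+1}^{-\kappa/2}\gtrsim\frac1{t_n}
$$
for all large $n$. The left-hand side is summable in $n$, but $\sum_n1/t_n=\infty$. This contradiction shows that $\cH^h_\infty(X)=0$.
\end{proof}

\section{Projections in Furstenberg directions}

In this section we prove Theorems~\ref{thm:proj} and~\ref{thm:infinite}. Let $(x,z)$ have distribution $\bbP=\mu\times\nu$, and let $\ell=\ell(x,z)$ be the line through $x$ and $z$. For $\delta>0$, consider the random variables
$$
U_\delta=\mu(\ell^\delta),\qquad V_\delta=\nu(\ell^\delta),\qquad M_\delta=\mu(B(x,\delta)),\qquad N_\delta=\nu(B(z,\delta)).
$$
Here $\ell^\delta$ is the closed $\delta$-neighbourhood of $\ell$. We use the Euclidean metric for $\mu$ and the angular metric for $\nu$. By Proposition~\ref{prop:nu}(i), $|x\times z|\asymp1$. So the distance of a point $y$ from $\ell(x,z)$ is comparable to $|\det(x,z,y)|$. For $y\in T$, it is also comparable to the distance between $\ell(x,z)$ and $\ell(y,z)$ in the pencil of lines through $z$.

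Let $Y$ be one of $U,V,M,N$. We call $\gamma\ge0$ \textit{admissible} for $Y$ if the random variable
$$
Y^*=\sup_{\delta>0}\delta^{-\gamma}Y_\delta
$$
satisfies $\bbP(Y^*>K)\lesssim K^{-\eta}$ for some $\eta>0$ and all $K\ge1$. The exponent $0$ is always admissible. Summing over dyadic $\delta$ gives the following criterion. If for some $C,\eta>0$,
\begin{equation}\label{eq:criterion}
\sup_{0<\delta<1}\bbP(Y_\delta>K^C\delta^\gamma)\lesssim K^{-\eta}\qquad\text{for all large }K,
\end{equation}
then every exponent in $[0,\gamma)$ is admissible for $Y$. Below, $\eta>0$ may decrease from one occurrence to the next, unless it is explicitly fixed.

We need one elementary fact. If $\rho,\rho'$ are finite measures on $\RP^1$ or $\RP^2$, and $C\ge1$ is fixed, then
\begin{equation}\label{eq:fubini}
\int\frac{\rho'(B(y,C\delta))}{\rho(B(y,\delta))}\,d\rho(y)\lesssim\|\rho'\|,
\end{equation}
where $\|\rho'\|$ is the total mass. To see this, exchange the integrals and cover a ball of radius $C\delta$ by boundedly many sets of diameter at most $\delta$.

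The next four lemmas pass admissible exponents between $U$, $V$, $M$ and $N$.

\subsection{From tubes to balls}

The first lemma is a quantitative version of the step from projections to balls in \cite[Theorem~1.3]{Barany}.

\begin{lemma}\label{lem:A}
If $\gamma\in[0,1]$ is admissible for $U$, then
$$
\sup_{0<r<1}\bbP\big(M_r>K^7r^{s-(1-\gamma)/2}\big)\lesssim K^{-\eta}.
$$
\end{lemma}

\begin{proof}
We may assume that $K$ is large. We may also assume that $K^3r<1$, since otherwise the event is empty. Let $x=\pi(\omega)$, where $\omega$ has distribution $\mu_K$. Let $w\in\cW(K^3r)$ be the prefix of $\omega$, and write $x=g_w(x')$. Put
$$
Z_w=\{z\in\spt\nu:|B_w^{-1}z|\ge c_0\|B_w^{-1}\|\}.
$$
We claim that, outside an event of probability $\lesssim K^{-\eta}$,
\begin{enumerate}[(a)]
\item $\alpha_2(w)\ge K^2r$;
\item $\dist(x',\partial T)\ge1/K$;
\item $U^*(x',B_w^{-1}z)\le K$ for some $z\in Z_w$.
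\end{enumerate}
For (a) use Lemma~\ref{lem:overshoot}, and for (b) use \eqref{eq:cond} and Lemma~\ref{lem:tube}. If (c) fails for $(w,x')$, then \eqref{eq:J} and Proposition~\ref{prop:nu}(ii) give
$$
\varphi(w)\lesssim\nu_w\{(m,z):U^*(x',z)>K\}.
$$
Integrate this over those $x'$ with respect to $\mu$, and sum over the words satisfying (a). By \eqref{eq:cond} and Proposition~\ref{prop:nu}(iii), the probability that (a) holds and (c) fails is $\lesssim(\log K)\,\bbP(U^*>K)$. This proves the claim.

Assume (a), (b) and (c). By Lemma~\ref{lem:geom}(iv), the distance from $x$ to the boundary of $g_w(T)$ is $\gtrsim Kr$. So $B(x,r)$ lies in the interior of $g_w(T)$, and it meets no other triangle $g_{w'}(T)$ with $w'\in\cW(K^3r)$. By \eqref{eq:cond},
$$
M_r\lesssim\varphi(w)\,\mu\big(g_w^{-1}B(x,r)\big).
$$
Let $z$ be as in (c). If $y\in g_w^{-1}B(x,r)$, then Lemma~\ref{lem:geom}(iii) gives
$$
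\frac{|\det(x',y,B_w^{-1}z)|}{|B_w^{-1}z|}
=\frac{|\langle(B_w^{-1})^*(x'\times y),z\rangle|}{|B_w^{-1}z|}
\lesssim\frac{r\|B_w\|^2}{\|B_w^{-1}\|}=\frac r{\alpha_1(w)}=:\delta.
$$
Thus $g_w^{-1}B(x,r)$ lies within distance $C\delta$ of the line $\ell(x',B_w^{-1}z)$, and
$$
M_r\lesssim K\varphi(w)\delta^\gamma=Kr\,\alpha_2(w)^{s-1}\delta^{\gamma-1}.
$$
Now $\alpha_2(w)\le K^3r$, and $\delta\gtrsim K^{-3/2}r^{1/2}$ by \eqref{eq:pisot}. Hence $M_r\lesssim K^6r^{s-(1-\gamma)/2}$.
\end{proof}

The corresponding lemma for $\nu$ uses the duality in Proposition~\ref{prop:nu}(iv).

\begin{lemma}\label{lem:C}
Suppose that $\gamma_V\in[0,1]$ is admissible for $V$ and $\gamma_M$ is admissible for $M$. Then every $\gamma\ge0$ with $\gamma<\gamma_M-1+\gamma_V/2$ is admissible for $N$.
\end{lemma}

\begin{proof}
Fix $0<\delta<1$ and a large $K$. Let
$$
\Omega=\{y\in T:\mu(B(y,\delta))\le K\delta^{\gamma_M}\},\qquad\Omega^\vee=Q\Pi_1\Omega\cup Q\Pi_2\Omega.
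$$
By Proposition~\ref{prop:nu}(iv), $\mu^\vee(T^\vee\setminus\Omega^\vee)\lesssim K^{-\eta}$. Since $\mu$ has no atoms, it also follows that every ball of radius $\delta$ meets $\Omega^\vee$ in a set of $\mu^\vee$-measure $\lesssim K\delta^{\gamma_M}$.

Call a pair $(v,z')\in\cV(\delta)\times\spt\nu$ \textit{good} if
\begin{enumerate}[(a)]
\item $\alpha_2(v)\ge\delta/K$;
\item $|B_v^{-1}z'|\ge\|B_v^{-1}\|/K$;
\item $V^*(x',z')\le K$ for some $x'\in g_v(T)$;
\item at least half of the mass of $\nu_v$ lies over $\Omega^\vee$.
\end{enumerate}
In the decomposition $\widetilde\nu=\sum_{v\in\cV(\delta)}(G_v)_*(J_v\widetilde\nu)$, keep only the good pairs. Let $\nu'\le\nu$ be the second marginal of the resulting measure.

We first show that $\|\nu-\nu'\|\lesssim K^{-\eta}$. By Lemma~\ref{lem:overshoot} and \eqref{eq:J}, the failure of (a) costs $\lesssim K^{-1/4}$, and the failure of (b) costs $\lesssim K^{s-2}$. The failure of (d) costs at most $2\mu^\vee(T^\vee\setminus\Omega^\vee)$. By \eqref{eq:overlap}, the pairs which satisfy (a) but not (c) have total mass
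$$
\lesssim\sum_{\delta/K\le\alpha_2(v)\le\delta}\big(\pi_*(\mu_K|_{[v]})\times\nu\big)(V^*>K)\lesssim(\log K)\,\bbP(V^*>K).
$$

Next we estimate $\nu'(B)$ for an arbitrary ball $B=B(z_0,\delta)$. For $v\in\cV(\delta)$, let $Z(v)$ be the set of points $z'$ such that $(v,z')$ is good and $B_v^{-1}z'\in B$. By \eqref{eq:J},
\begin{equation}\label{eq:nuprime}
\nu'(B)\lesssim\sum_{v\in\cV(\delta)}\varphi(v)\,\nu(Z(v)).
\end{equation}
Suppose that $z'\in Z(v)$. By (b) and Lemma~\ref{lem:geom}(i), every $m\in T^\vee$ satisfies
$$
\frac{|\langle B_v^*m,B_v^{-1}z'\rangle|}{|B_v^*m|\,|B_v^{-1}z'|}\lesssim K\alpha_2(v)\le K\delta.
$$
So the first marginal of $\nu_v$ is carried by the strip $\{m\in T^\vee:|\langle m,z_0\rangle|\le CK\delta\}$. This strip can be covered by $\lesssim K/\delta$ balls of radius $\delta$. By (d) and Proposition~\ref{prop:nu}(ii),(iii),
\begin{equation}\label{eq:first}
\sum_{v:\,Z(v)\ne\emptyset}\varphi(v)\lesssim K^2\delta^{\gamma_M-1}.
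\end{equation}
Now fix $z'\in Z(v)$, and let $x'=g_v(y)$ be as in (c). For any $z''\in Z(v)$, the angle between $B_v^{-1}z'$ and $B_v^{-1}z''$ is $\lesssim\delta$. Therefore
$$
|\det(x',z',z'')|=\frac{|\det(y,B_v^{-1}z',B_v^{-1}z'')|}{|B_vy|_1}
\lesssim\frac{\delta\|B_v^{-1}\|^2}{\|B_v\|}=\frac{\delta\,\alpha_1(v)}{\alpha_2(v)}\lesssim K\delta^{1/2},
$$
by (a) and \eqref{eq:pisot}. So $Z(v)$ lies within distance $CK\delta^{1/2}$ of $\ell(x',z')$, and (c) gives $\nu(Z(v))\lesssim K^2\delta^{\gamma_V/2}$. Together with \eqref{eq:nuprime} and \eqref{eq:first}, this yields
$$
\nu'(B)\le K^5\delta^{\gamma_M-1+\gamma_V/2}
$$
for large $K$.

If $N_\delta$ is more than twice this bound, then $(\nu-\nu')(B(z,\delta))>\nu(B(z,\delta))/2$. By \eqref{eq:fubini}, this event has probability $\lesssim\|\nu-\nu'\|\lesssim K^{-\eta}$. The lemma follows from \eqref{eq:criterion}.
\end{proof}

\subsection{From balls to tubes}

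The next lemma is Kaufman's argument \cite{Kaufman}, applied to the radial projections of $\nu$.

\begin{lemma}\label{lem:D}
Suppose that $\gamma_U$ is admissible for $U$ and $\gamma_N$ is admissible for $N$. Then every $\gamma\ge0$ with $\gamma<\min\{\gamma_U,\gamma_N\}$ is admissible for $V$.
\end{lemma}

\begin{proof}
Let $0\le\gamma<\min\{\gamma_U,\gamma_N\}$. Fix distinct points $z,z'\in\spt\nu$ at distance $d$. The lines through $z$ which pass within $\delta$ of $z'$ form an arc of length $\lesssim\delta/d$ in the pencil. So, if one point $x_0\in T$ satisfies $z'\in\ell(x_0,z)^\delta$ and $U^*(x_0,z)\le K$, then all points $x\in T$ with $z'\in\ell(x,z)^\delta$ lie within distance $C\delta/d$ of $\ell(x_0,z)$. Hence
$$
\mu\{x:z'\in\ell(x,z)^\delta,\ U^*(x,z)\le K\}\lesssim K\min\{1,(\delta/d)^{\gamma_U}\}\le K(\delta/d)^\gamma.
$$
If $N^*(z)\le K$, then $\nu(\{z\})=0$ and $\int\dist(z,z')^{-\gamma}d\nu(z')\lesssim K$. By Fubini's theorem,
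$$
\int_{\{U^*\le K,\ N^*\le K\}}V_\delta\,d\bbP\lesssim K^2\delta^\gamma.
$$
By Markov's inequality, $\bbP(V_\delta>K^3\delta^\gamma)\lesssim K^{-\eta}$. Now apply \eqref{eq:criterion}.
\end{proof}

For $\mu$ we use the Fourier analytic estimate behind Falconer's bound for exceptional projections \cite{Falconer}. Note that the exponent $1$ itself is allowed in the conclusion.

\begin{lemma}\label{lem:B}
Suppose that $\gamma_V$ is admissible for $V$ and $\gamma_M$ is admissible for $M$. Then every $\gamma\in[0,1]$ with $\gamma<\gamma_V+\gamma_M-1$ is admissible for $U$.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ with $\gamma+3\varepsilon<\gamma_V+\gamma_M-1$. Parametrise the lines in the plane of $\Delta$ by their angle and their signed distance from a fixed point of $T$. This gives a metric and a measure $d\ell$ on the space of lines. We regard $U_\delta$ and $V_\delta$ as functions of the line. Fix a large constant $C_0$, and a smooth even function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. For a measure $\rho$ on $T$, put
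$$
F_\delta\rho(\ell)=\frac1\delta\int\chi\Big(\frac{\dist(y,\ell)}\delta\Big)\,d\rho(y).
$$
Then $U_\delta\le\delta F_\delta\mu\le U_{2\delta}$.

Let $\delta$ be small. Let $\mu'$ be the restriction of $\mu$ to $\{y:\mu(B(y,\delta))\le\delta^{\gamma_M-\varepsilon}\}$, and let $\mu''=\mu-\mu'$. By admissibility, we can fix $\eta\in(0,\varepsilon/10)$, independent of $\delta$, such that
$$
\|\mu''\|\lesssim\delta^{2\eta}\qquad\text{and}\qquad\bbP(V_{C_0\delta}>\delta^{\gamma_V-\varepsilon})\lesssim\delta^{2\eta}.
$$
For fixed $z$, apply \eqref{eq:fubini} to the radial projections of $\mu$ and $\mu''$ from $z$. By Markov's inequality, outside an event of probability $\lesssim\delta^\eta$ we have
\begin{equation}\label{eq:typical}
V_{C_0\delta}\le\delta^{\gamma_V-\varepsilon},\qquad U_{C_0\delta}\le\delta^{-\eta}U_\delta,\qquad\mu''(\ell^{C_0\delta})\le\delta^\eta U_\delta.
\end{equation}

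Let $D=F_\delta\mu'-F_{2\delta}\mu'$. By Plancherel's theorem on each projection,
$$
\int|D|^2d\ell\asymp\int_{\bbR^2}|\widehat{\mu'}(\xi)|^2\,\frac{|\widehat\chi(\delta|\xi|)-\widehat\chi(2\delta|\xi|)|^2}{|\xi|}\,d\xi
\lesssim\delta\int_{\bbR^2}\frac{|\widehat{\mu'}(\xi)|^2}{(1+\delta|\xi|)^4}\,d\xi.
$$
Convolving $\mu'$ with a bump function at scale $1/R$ gives the standard bound
$$
\int_{|\xi|\le R}|\widehat{\mu'}(\xi)|^2d\xi\lesssim R^2\int\mu'(B(y,1/R))\,d\mu'(y).
$$
The right-hand side is at most $R^2\delta^{\gamma_M-\varepsilon}$ when $R\ge1/\delta$. Summing over $R=2^j/\delta$, $j\ge0$, we obtain
\begin{equation}\label{eq:L2}
\int|D|^2d\ell\lesssim\delta^{\gamma_M-1-\varepsilon}.
\end{equation}

Call a line meeting $T$ \textit{bad} if it satisfies \eqref{eq:typical} and
$$
U_\delta\ge\delta^{\gamma+\eta},\qquad|D|\ge\delta^{\eta-1}U_\delta.
$$
Let $\{\ell_j\}$ be a maximal $\delta$-separated family of bad lines. Within distance $\delta$ of $\ell_j$, the gradient of $D$ is $\lesssim\delta^{-2}U_{C_0\delta}(\ell_j)\le\delta^{-2-\eta}U_\delta(\ell_j)$. Hence $|D|\ge\frac12\delta^{\eta-1}U_\delta(\ell_j)$ on a ball around $\ell_j$ of radius comparable to $\delta^{1+2\eta}$. These balls are disjoint, so \eqref{eq:L2} gives
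$$
\sum_jU_\delta(\ell_j)^2\lesssim\delta^{\gamma_M-1-\varepsilon-6\eta}.
$$
If $\ell(x,z)$ is within distance $\delta$ of $\ell_j$, then both $x$ and $z$ lie in $\ell_j^{C_0\delta}$. Since $x$ and $z$ are independent,
\begin{align*}
\bbP(\ell\text{ is bad})&\le\sum_jU_{C_0\delta}(\ell_j)V_{C_0\delta}(\ell_j)
\le\delta^{\gamma_V-\varepsilon-\eta}\,\delta^{-\gamma-\eta}\sum_jU_\delta(\ell_j)^2\\
&\lesssim\delta^{\gamma_V+\gamma_M-1-\gamma-2\varepsilon-8\eta}\le\delta^\eta.
\end{align*}

Suppose that $\ell$ satisfies \eqref{eq:typical} and is not bad. If $U_\delta<\delta^{\gamma+\eta}$, then $F_\delta\mu\le U_{C_0\delta}/\delta\le\delta^{\gamma-1}$. Otherwise,
$$
|F_\delta\mu-F_{2\delta}\mu|\le|D|+\delta^{-1}\mu''(\ell^{C_0\delta})\le2\delta^\eta F_\delta\mu.
$$
Thus, outside an event of probability $\lesssim\delta^\eta$,
\begin{equation}\label{eq:step}
F_\delta\mu\le\max\big\{\delta^{\gamma-1},\ (1+4\delta^\eta)F_{2\delta}\mu\big\}.
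\end{equation}
Fix a small dyadic $\delta_0$. Outside an event of probability $\lesssim\delta_0^\eta$, the inequality \eqref{eq:step} holds for all dyadic $\delta\le\delta_0$. The product of the factors $1+4\delta^\eta$ converges, $F_{2\delta_0}\mu\le1/\delta_0$, and $\gamma\le1$. So we get $F_\delta\mu\lesssim\delta_0^{-1}\delta^{\gamma-1}$ for all these $\delta$. It follows that $\sup_\delta\delta^{-\gamma}U_\delta\lesssim\delta_0^{-1}$ outside this event. As $\delta_0$ was arbitrary, $\gamma$ is admissible.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Let $\beta_U$ and $\beta_V$ be the suprema of the exponents in $[0,1]$ which are admissible for $U$ and $V$. Let $\beta_M$ and $\beta_N$ be the suprema of all exponents admissible for $M$ and $N$. By Lemmas~\ref{lem:A}, \ref{lem:C}, \ref{lem:D} and~\ref{lem:B}, in this order,
\begin{align*}
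\beta_M&\ge s-\frac{1-\beta_U}2,&\beta_N&\ge\beta_M-1+\frac{\beta_V}2,\\
\beta_V&\ge\min\{\beta_U,\beta_N\},&\beta_U&\ge\min\{1,\beta_V+\beta_M-1\}.
\end{align*}
Since $s>3/2$, the first inequality gives $\beta_M>1$. Suppose that $\beta_V<1$. Then $\beta_U>\beta_V$ by the last inequality. The first two give
$$
\beta_N\ge s-\frac32+\frac{\beta_U+\beta_V}2>\beta_V.
$$
This contradicts the third inequality. Therefore $\beta_V=1$ and $\beta_V+\beta_M-1>1$. By Lemma~\ref{lem:B}, the exponent $1$ is admissible for $U$.

Part (ii) now follows from Lemma~\ref{lem:A} with $\gamma=1$. For part (i), let $\mu_z$ be the radial projection of $\mu$ from $z$. The random variable $\sup_\delta U_\delta/\delta$ has a finite moment of some order $\eta>0$. So, for $\nu$-almost every $z$, the Hardy--Littlewood maximal function of $\mu_z$ is finite $\mu_z$-almost everywhere, and its $\eta$th power is $\mu_z$-integrable. The first property implies that $\mu_z$ is absolutely continuous. The second implies that its density belongs to $L^{1+\eta}$.
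\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let $\eta$ be as in Theorem~\ref{thm:proj}, and put $A=2/\eta$. Apply Theorem~\ref{thm:proj}(ii) with $r=e^{-n}$ and $K=n^A$. By the Borel--Cantelli lemma, $\mu$-almost every $x$ satisfies $\mu(B(x,r))\lesssim h_A(r)$ for all sufficiently small $r$. Hence, for $a>A$,
$$
\lim_{r\to0}\frac{\mu(B(x,r))}{h_a(r)}=0\qquad\text{for $\mu$-almost every }x.
$$
By the mass distribution principle, every set of finite $\cH^{h_a}$-measure is $\mu$-null. Since $\mu(\cR)=1$, the set $\cR$ is not a countable union of such sets.
\end{proof}

\end{document}
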